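# Identity testing for all bounded-read arithmetic formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** An arithmetic formula is read-$k$ if each variable labels at most $k$ leaves. For every constant $k$ and over every field, we give a deterministic polynomial-time identity test for read-$k$ formulas, with no restriction on depth and no multilinearity assumption. This was previously known only for $k\le4$. We also construct hitting sets of size $n^{O_k(\log\log n)}$ for read-$k$ formulas and their affine orbits when the characteristic is zero or exceeds $k$, and of size $n^{O_k(\log n)}$ in every characteristic.

## 1. Introduction

Polynomial identity testing asks whether a formula computes the zero polynomial. A *white-box* test is given the formula. A *black-box* test evaluates it on a *hitting set*, which contains a non-root of every nonzero polynomial in the class.

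### Previous results

- **Sums of $k$ read-once formulas.** Shpilka and Volkovich [SV15] gave an $n^{O(k)}$ white-box test. Minahan and Volkovich [MV18] obtained the same bound in the black-box setting.
- **Multilinear read-$k$ formulas.** Anderson, van Melkebeek and Volkovich [AvMV15] gave an $n^{k^{O(k)}}$ white-box test and an $n^{k^{O(k)}+O(k\log n)}$ black-box test.
- **Bounded read and bounded depth.** Agrawal, Saha, Saptharishi and Saxena [ASSS16] gave polynomial-size hitting sets in zero or large characteristic.
- **Read-2 and read-3.** Mahajan, Rao and Sreenivasaiah [MRS14] gave polynomial-time white-box tests. Prakriya [Pra19] gave quasi-polynomial black-box tests.
- **Read-4.** Kaplan and Shpilka [KS26] recently gave a polynomial-time white-box test and a quasi-polynomial black-box test, also for affine orbits, in characteristic zero or at least 5.
- **Read-$k$ for $k\ge5$.** The best bound we know is the white-box bound $2^{\tilde O(n^{1-1/2^{k-1}})}$ of Anderson, Forbes, Saptharishi, Shpilka and Volk [AFSSV18]. It holds for read-$k$ oblivious branching programs, which simulate these formulas.
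- **Affine orbits of read-once formulas.** Medini and Shpilka [MS21] gave hitting sets of size $n^{O(\log n)}$. See also Saha and Thankey [ST21].

### New results

Throughout, $n\ge4$ in the complexity bounds, and
$$c_k=(6k)^{6k^2},\qquad d_k=kc_k .$$
A finite field that is too small is replaced by an extension.

**Theorem 1.** Over any field, one can decide deterministically whether an $n$-variate read-$k$ formula of size $s$ is identically zero, using $s^{O(1)}n^{O(d_k)}$ field operations. Over $\mathbb Q$ and finite fields, the bit complexity is polynomial for fixed $k$.

Let $\mathcal O_k(n)$ be the class of polynomials $f\circ\ell$, where $f$ has a read-$k$ formula in $m\le n$ variables and $\ell$ is a surjective affine map from $n$-space to $m$-space. This class contains the read-$k$ formulas and their affine orbits.

**Theorem 2.** The class $\mathcal O_k(n)$ has a hitting set of size

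- **(a)** $(kn)^{O(d_{2k}+k\log\log n)}$, if the characteristic is zero or exceeds $k$;
- **(b)** $(kn)^{O(d_{2k}\log(kn))}$, in every characteristic.

Each can be constructed in time polynomial in its size bound.

Theorem 1 settles the white-box problem for every constant $k$. To our knowledge, no hitting set of size $n^{o(\log n)}$ was known even for read-2 formulas, for multilinear bounded-read formulas, or for orbits of read-once formulas. For the last class, part (a) applies over every field.

Both theorems rest on a concentration theorem. A *multiplicand* is a child of a product gate. A formula is *regular at a point $a$* if no multiplicand vanishes at $a$.

**Theorem 3.** Suppose a read-$k$ formula computes $f\ne0$ and is regular at $a$. Then $f(a+x)$ has a monomial involving fewer than $c_k$ variables, and hence of degree less than $d_k$.

### Ideas and credit

The starting point is low-support concentration after a shift [ASS13], in the form that Agrawal, Gurjar, Korwar and Saxena [AGKS13] developed for read-once branching programs with invertible factors. They shift so that every factor has an invertible constant term. Along a long nested chain, a bounded rank must stop growing. Invertibility then transports the resulting dependence through the other factors.

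Regularity is the analogous invertibility condition for formulas: every path computes an affine map that is invertible at $a$. We run the chain argument on nested subformulas, using transcendence degree in place of linear rank.

Recasting concentration as a statement about divisibility is the "hardness of representation" method of [SV15, AvMV15, KS26]. Lemma 5 is Kalorkoti's decomposition [Kal85]. Transcendence degree was used for identity testing in [BMS13, ASSS16]. Induction on $k$ through a subformula containing every occurrence of a variable comes from [AvMV15].

Theorem 2(a) needs one further idea: at a suitable point, the lowest-degree part of a read-$k$ formula is a *read-once* formula in independent linear forms.

## 2. Preliminaries

A formula is a rooted binary tree. Its leaves are labelled by variables or constants, and its internal nodes by $+$ or $\times$. Larger fan-in and scalars on edges can be simulated without additional reads. We write $f_v$ for the polynomial at node $v$. The nodes *below* $v$ are those of its subtree, including $v$. A read-$k$ formula has degree at most $k$ in each variable.

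If $w$ is below $v$, following the path from $w$ to $v$ gives the **path identity**
$$f_v=\alpha f_w+\beta. \tag{1}$$
Here $\alpha$ and $\beta$ are polynomials in the variables labelling leaves below $v$ but not below $w$. The polynomial $\alpha$ is the product of the multiplicands hanging off the path.

**Lemma 4.**

**(a)** Let $\pi:A\to B$ be a surjective homomorphism of $K$-algebras that are integral domains. If $\operatorname{trdeg}_K A=r<\infty$ and $\ker\pi\ne0$, then $\operatorname{trdeg}_K B<r$.

**(b)** Let $E\subseteq E'$ be fields and $R$ a set of variables. Suppose $g=\alpha h+\beta$, where $g,h\in E'[R]$, $\alpha,\beta\in E[R]$ and $\alpha\ne0$. Then the coefficients of $g$ and the coefficients of $h$ generate the same field over $E$.

*Proof.* (a) Suppose $\pi(g_1),\dots,\pi(g_r)$ are algebraically independent. Then $g_1,\dots,g_r$ is a transcendence basis of $A$. A nonzero $H\in\ker\pi$ therefore satisfies a nontrivial relation $\sum_i p_i(g_1,\dots,g_r)H^i=0$. After dividing by a power of $H$, we may assume $p_0\ne0$. Applying $\pi$ gives a contradiction.

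(b) On polynomials of bounded degree, multiplication by $\alpha$ is an injective linear map defined over $E$. It has a left inverse defined over $E$. So each list of coefficients is an affine function over $E$ of the other. ∎

Fix a read-$k$ formula over $\mathbb F$ with variable set $X$. A *forest* $\mathcal F$ is a set of nodes whose subtrees are pairwise disjoint. For $R\subseteq X$, regard each $f_v$ with $v\in\mathcal F$ as a polynomial in $R$. Let
$$C(\mathcal F,R)\subseteq\mathbb F[X\setminus R]$$
be the set of all their coefficients.

**Lemma 5.** The leaves of $\mathcal F$ not labelled by $R$ can be partitioned into at most $|\mathcal F|+2k|R|$ blocks, each contained in one tree, so that the following holds. Each block has two associated polynomials in the variables labelling it, and $C(\mathcal F,R)$ lies in the $\mathbb F$-algebra generated by all these polynomials.

*Proof.* A tree without $R$-leaves forms one block, and we associate its output with it.

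In every other tree, mark the $R$-leaves and the nodes both of whose children have an $R$-leaf below them. At most $2k|R|$ nodes are marked in total. From a marked node $w$, walk up within its tree as far as possible without meeting another marked node, ending at $\hat w$. The leaves below $\hat w$ but not below $w$ form a block, possibly empty, with no $R$-leaves. Its two polynomials are $\alpha_w,\beta_w$ from $f_{\hat w}=\alpha_wf_w+\beta_w$.

The root of the tree, and each child of a marked node, equals some $\hat w$. By induction up the tree, the output is a polynomial in $R$ and the $\alpha_w,\beta_w$. These last polynomials are free of $R$, which proves the claim. ∎

## 3. The concentration theorem

**Proposition 6.** Let a read-$k$ formula over any field $\mathbb F$ compute $f\ne0$. Let $T$ be a set of variables, each of which divides $f$ but divides no multiplicand. Then $|T|<c_k$.

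*Proof.* Let $m_v(x)$ be the number of leaves below $v$ labelled $x$. Define the *weight* of $x$ in a forest $\mathcal F$ to be
$$\sum_{v\in\mathcal F:\ m_v(x)>0}\bigl(2m_v(x)-1\bigr).$$
A *state of level $j$* consists of a forest $\mathcal F$, disjoint variable sets $R\subseteq X$ and $S\subseteq T$, and a polynomial $H$, such that:

1. $|\mathcal F|\le j+1$ and $|R|\le2kj$.
2. Every $x\in S$ has weight at most $2k-1-j$.
3. $H$ is a nonzero element of $\mathbb F[X\setminus S][C(\mathcal F,R)]$, and every $x\in S$ divides $H$.

The tuple $(\{\text{root}\},\varnothing,T,f)$ is a state of level $0$. By condition 3, every $x\in S$ occurs in $\mathcal F$ and so has positive weight. Thus a state of level $2k-1$ has $S=\varnothing$.

Put $\Lambda=(128k^3)^k$.

> **Claim.** Let $j\le 2k-2$ and $t\ge2$. If there is a state of level $j$ with $|S|\ge\Lambda t$, then there is a state $(\mathcal F',R',S',H')$ of level $j+1$ with $|S'|\ge t$.

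If $|T|\ge\Lambda^{2k}$, applying the claim $2k-1$ times gives a contradiction. Since $\Lambda^{2k}\le c_k$, it remains to prove the claim. Write $C=C(\mathcal F,R)$.

**Step 1: a bounded rank function.** Lemma 5 gives $N$ blocks, where $N+1\le8k^3$ by condition 1. Each $x\in S$ occurs in a nonempty set of at most $k$ blocks, and there are at most $(8k^3)^k$ such sets. Hence there is $S_0\subseteq S$ with
$$|S_0|\ge16^kt\ge2^{2k+2}t \tag{2}$$
whose variables all occur in exactly the same blocks. In particular, the subtree of some $u\in\mathcal F$ contains every variable of $S_0$.

For $A\subseteq S_0$, let $\rho(A)$ be the transcendence degree of $C$ over $\mathbb F(X\setminus A)$. This function is monotone, and $\rho(\varnothing)=0$. At most $2k$ of the block polynomials involve $S_0$, so $\rho(A)\le2k$. Moreover,
$$\rho(A)=\operatorname{trdeg}_{\mathbb F}\bigl(C\cup(X\setminus A)\bigr)-|X\setminus A|.$$
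Transcendence degree is a matroid rank function, so $\rho$ is submodular. Therefore, if $Q\subseteq A$ and $\rho(Q)<\rho(A)$, adding some single element of $A$ to $Q$ increases $\rho$. Consequently,
$$\text{every }A\subseteq S_0\text{ contains a set }Q\text{ with }|Q|\le2k\text{ and }\rho(Q)=\rho(A). \tag{3}$$

**Step 2: a dichotomy.** For $v$ below $u$, define
$$A_v=\{x\in S_0:\ m_v(x)=m_u(x)\}.$$
These sets shrink as we descend the tree. We have $A_u=S_0$, and $|A_v|\le1$ when $v$ is a leaf. We show that one of the following holds.

- **(i)** Some node $v$ with children $v_1,v_2$ has $|A_v\setminus(A_{v_1}\cup A_{v_2})|\ge t$.
- **(ii)** Some node $v$ has a node $w$ below it with $\rho(A_w)=\rho(A_v)$ and $|A_v\setminus A_w|\ge t$.

Suppose both fail. We prove by induction on $r$ that
$$\rho(A_v)\le r\quad\Longrightarrow\quad|A_v|\le2t(2^{r+1}-1).$$
Choose a deepest $w$ below $v$ with $\rho(A_w)=\rho(A_v)$. If $w$ is a leaf, then $|A_v|\le t+1\le2t$. Otherwise both children of $w$ have smaller $\rho$-value, so $r\ge1$ and
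$$|A_v|\le t+t+2\cdot2t(2^r-1)=2t(2^{r+1}-1).$$
Taking $v=u$ and $r=2k$ contradicts (2).

**Step 3: case (i).** Let $S'=A_v\setminus(A_{v_1}\cup A_{v_2})$. Obtain $\mathcal F'$ by replacing $u$ with $v_1$ and $v_2$. Keep $R'=R$ and $H'=H$.

Each $x\in S'$ occurs below both children, so its weight drops by one. In $f_u=\alpha f_v+\beta$, the polynomials $\alpha,\beta$ are free of $S'$, and $f_v$ is the sum or product of $f_{v_1}$ and $f_{v_2}$. Thus $C\subseteq\mathbb F[X\setminus S'][C(\mathcal F',R)]$, and all three conditions hold.

**Step 4: case (ii).** Let $r=\rho(A_w)=\rho(A_v)$. By (3), choose $Q\subseteq A_w$ with $|Q|\le2k$ and $\rho(Q)=r$. Put
$$S'=A_v\setminus A_w,\qquad R'=R\cup Q,\qquad \mathcal F'=(\mathcal F\setminus\{u\})\cup\{w\}.$$
Each $x\in S'$ loses an occurrence, so conditions 1 and 2 hold. We now construct $H'$.

Fix $x\in S'$, and let $K_x=\mathbb F(X\setminus(Q\cup\{x\}))$. Since $Q\subseteq Q\cup\{x\}\subseteq A_v$, the domain $K_x[C]$ has transcendence degree $r$ over $K_x$. It contains $H\ne0$, and setting $x=0$ kills $H$. Lemma 4(a) gives
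$$\operatorname{trdeg}_{K_x}(C|_{x=0})<r. \tag{4}$$
In particular, $r\ge1$.

Next we cancel the path from $w$ to $u$. Write $f_u=\alpha f_w+\beta$, and put $C'=C(\mathcal F',R)$. Since $Q\subseteq A_w$, the polynomials $\alpha,\beta$ are free of $Q$. Since $\alpha$ is a product of multiplicands and $x\in T$, we have $\alpha|_{x=0}\ne0$. Apply Lemma 4(b) both before and after setting $x=0$. It shows that:

- $C$ and $C'$ generate the same field over $\mathbb F(X\setminus Q)$;
- $C|_{x=0}$ and $C'|_{x=0}$ generate the same field over $K_x$.

By the first statement, there are $g_1,\dots,g_r\in C'$ that are algebraically independent over $\mathbb F(X\setminus Q)$. Their choice does not depend on $x$. By the second statement and (4), for every $x\in S'$ the polynomials $g_i|_{x=0}$ satisfy a nontrivial relation over $K_x$. Let $D$ bound the degrees of these finitely many relations.

Form a matrix $M$ with one row for each product $g_1^{e_1}\cdots g_r^{e_r}$ with $\sum e_i\le D$. The row lists the coefficients of that product as a polynomial in $Q$. All entries lie in $\mathbb F[C(\mathcal F',R')]$.

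The rows are linearly independent over $\mathbb F(X\setminus Q)$, so some minor $H'$ using all rows is nonzero. For each $x\in S'$, the rows of $M|_{x=0}$ are dependent. Hence $H'|_{x=0}=0$, that is, $x$ divides $H'$. This proves condition 3 and the claim. ∎

**Proof of Theorem 3.** Work over a field containing the coordinates of $a$. Choose a monomial of $f(a+x)$ with the fewest variables, and let $T$ be its set of variables. Replace each leaf $x_i$ by $a_i+x_i$ if $x_i\in T$, and by $a_i$ otherwise.

The resulting formula is read-$k$ and nonzero. By minimality of $T$, each of its monomials contains every variable of $T$. By regularity, each multiplicand has a nonzero constant term. Proposition 6 gives $|T|<c_k$. ∎

## 4. The white-box test

**Proof of Theorem 1.** Fix a set $W$ of $k+1$ field elements containing $0$. Let $B\subseteq W^n$ consist of the vectors with fewer than $c_k$ nonzero coordinates. Then $|B|=n^{O(d_k)}$. If $f$ and $a$ satisfy the hypotheses of Theorem 3, then $f$ has a non-root in $a+B$, because its individual degrees are at most $k$.

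Process the nodes from the leaves upward, starting with $a=0$. Maintain the invariant that every processed node is either known to be identically zero or is nonzero at $a$.

A product gate is zero exactly when a child is zero. Otherwise it is already nonzero at $a$.

Now let $v$ be a leaf or a sum gate. In its subformula, replace every maximal proper subformula computing zero by the leaf $0$. Every remaining product gate is a nonzero polynomial, so its children are nonzero at $a$. Thus $f_v$ has a read-$k$ formula that is regular at $a$, and evaluating it on $a+B$ decides whether it is zero.

Suppose we find $b\in B$ with $f_v(a+b)\ne0$. For $w=v$, and for every previously processed nonzero node $w$, the univariate polynomial $f_w(a+\tau b)$ is nonzero and has degree at most $s$. Among any $s^2+1$ values of $\tau$, one is a root of none of these polynomials. Find it and replace $a$ by $a+\tau b$. This restores the invariant.

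Processing the root answers the question within the stated number of operations. Over $\mathbb Q$, take $W=\{0,\dots,k\}$ and $0\le\tau\le s^2$. All evaluation points then have integer coordinates of magnitude $O(ks^3)$. Over a finite field, an extension with more than $\max(k,s^2)$ elements suffices. ∎

## 5. Hitting sets in every characteristic

From now on, hitting sets are required to work for polynomials with coefficients in *any extension* $K$ of the base field. A *generator* is a polynomial map $G$ in new seed variables. It *hits* a polynomial $F\ne0$ if $F(G)\ne0$. We also view $G$ as a point over the field of rational functions in its seeds. Summands of a generator always use disjoint seeds.

For $f\ne0$, let $\operatorname{in}_af$ be the nonzero homogeneous component of $f(a+x)$ of least degree, and let $\operatorname{ord}_af$ be that degree. If $\ell$ is a surjective affine map with linear part $\ell_0$, then
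$$\operatorname{in}_p(f\circ\ell)=(\operatorname{in}_{\ell(p)}f)\circ\ell_0,\qquad \operatorname{ord}_p(f\circ\ell)=\operatorname{ord}_{\ell(p)}f. \tag{5}$$

We use the generator of [SV15]. Let $L_1,\dots,L_n$ be the Lagrange basis polynomials for $n$ distinct field elements, and set
$$U_d=\sum_{j=1}^d\eta_j\bigl(L_1(\tau_j),\dots,L_n(\tau_j)\bigr).$$
This map specializes to a parametrization of any coordinate subspace of dimension at most $d$, including $\{0\}$. A monomial of degree at most $d$ involves at most $d$ variables. Therefore
$$\operatorname{ord}_pF\le d\quad\Longrightarrow\quad F(p+U_d)\ne0. \tag{6}$$

**Proof of Theorem 2(b).** Put $d=d_{2k}$. We show by induction on $j$ that $U_{jd}$ hits $f\circ\ell$ whenever $f\ne0$ has a read-$k$ formula with fewer than $2^j$ variable leaves. For $j=0$, the polynomial is constant.

Suppose the formula has fewer than $2^{j+1}$ variable leaves. After deleting zero summands, no node computes zero. We may assume that at least $2^j$ variable leaves remain. Let $v$ be a deepest node with at least $2^j$ variable leaves below it, and put $a=\ell(U_{jd})$. Every node off the root-to-$v$ path has fewer than $2^j$ variable leaves below it, and so is nonzero at $a$.

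Write $f=\alpha f_v+\beta$, and adjoin a transcendental constant $\zeta$. Then
$$f=(\alpha\zeta+\beta)+\alpha\cdot(f_v-\zeta).$$
Compute the first summand by replacing the subformula at $v$ with the leaf $\zeta$. At $a$, every node on the path then takes a value of degree exactly one in $\zeta$, so it is nonzero. Compute the second summand by multiplying $f_v+(-\zeta)$ by the multiplicands that make up $\alpha$.

This is a read-$2k$ formula for $f$ that is regular at $a$. Theorem 3 gives $\operatorname{ord}_af<d$, and (5) and (6) complete the induction.

Take $j=\lceil\log_2(kn+1)\rceil$. The resulting nonzero polynomial has $2jd$ seeds and degree at most $kn^2$ in each. Evaluating the generator on a grid of side $kn^2+1$ gives the hitting set. ∎

## 6. Initial forms are read-once

Fix a formula $\Phi$ and a point $a$, possibly over an extension field.

- A *fragment* of $\Phi$ is obtained from a subformula by replacing some of its subformulas, possibly none, with the leaf $0$.
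- A fragment computing $g$ is *critical* if it is regular at $a$, $g\ne0$, and $g(a)=0$.
- A variable is *private* to a fragment if all its occurrences in $\Phi$ lie in that fragment.

Write $D_ag=\sum_i\partial_ig(a)\,x_i$. Consider the following property.

> **(P)** Every critical fragment, computing $g$ say, has a private variable $z$ with $\partial_zg(a)\ne0$.

**Lemma 7.** Suppose $\Phi$ computes $f\ne0$ and (P) holds. Then
$$\operatorname{in}_af=P(D_ag_1,\dots,D_ag_q),$$
where $q\ge0$, $P$ has a read-once formula, and $g_1,\dots,g_q$ are computed by critical fragments with pairwise disjoint sets of variable leaves. The linear forms $D_ag_i$ are linearly independent.

*Proof.* By (P), in any family of such disjoint critical fragments, each form $D_ag_i$ contains a variable that occurs in none of the others. This proves independence.

We construct the representation for each nonzero $f_v$ by induction, using only fragments below $v$. If $f_v(a)\ne0$, its initial form is a constant. If $v$ is a product gate, multiply the representations of its children.

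In the remaining case, $v$ is a leaf or a sum gate, and $f_v(a)=0$. Let $w_1,\dots,w_p$ be the topmost product gates below $v$ that vanish at $a$. Replace each $w_i$ with a new variable $\xi_i$, obtaining a formula for a polynomial $h(x,\xi)$.

At $(a,0)$, each remaining node takes the value it originally took at $a$. By the choice of the $w_i$, every remaining product gate is nonzero there, and so are its children. Hence the fragment computing $g=h(x,0)$ is regular at $a$. By (1), we also have
$$\mu_i:=\partial_{\xi_i}h(a,0)\ne0.$$
Write $h=g+\sum_i\xi_ih_i$. Then $h_i(a,0)=\mu_i$, and substituting back gives
$$f_v=g+\sum_i f_{w_i}\tilde h_i,\qquad \tilde h_i(a)=\mu_i.$$

Discard the summands that are identically zero. If $g$ remains, its fragment is critical, and $\operatorname{in}_ag=D_ag$ by (P). Every other remaining summand has initial form $\mu_i\operatorname{in}_af_{w_i}$, to which the induction hypothesis applies.

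All the fragments involved have disjoint sets of variable leaves. Thus these initial forms are read-once polynomials in disjoint subsets of one linearly independent family of forms. They have positive degree, so they cannot cancel. The sum of those of least degree is therefore $\operatorname{in}_af_v$, and it is read-once. ∎

## 7. Orbits of read-once formulas

**Proposition 8.** In every characteristic, $\mathcal O_1(n)$ has a hitting set of size $n^{O(\log\log n)}$, constructible in time $n^{O(\log\log n)}$.

*Proof.* Let $q\ge2$ and $n=q^2$. Suppose $\mathcal H$ hits $\mathcal O_1(q)$ and has size $h(q)$. We construct a hitting set for $\mathcal O_1(n)$.

**Step 1: formulas in at most $q$ forms.** Let $\mathcal R$ consist of the members $f\circ\ell$ of $\mathcal O_1(n)$ for which $f$ has at most $q$ variables. We use the rank condenser of Gabizon and Raz [GR08],
$$V_\sigma=(\sigma^{ij})_{1\le i\le n,\ 1\le j\le q}.$$
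If an $m\times n$ matrix $A$ has rank $m\le q$, then $AV_\sigma$ has rank $m$ for all but at most $nq^2$ values of $\sigma$. To see this, apply row operations so that the polynomials $p_i(z)=\sum_jA_{ij}z^j$ have degrees $e_1<\dots<e_m$. By the rearrangement inequality, the minor $\det(p_i(\sigma^j))_{i,j\le m}$ is nonzero and has degree $\sum_i ie_i\le nq^2$.

Let $\mathcal H_1$ consist of the points $V_\sigma p$, where $p\in\mathcal H$ and $\sigma$ takes $n^2+1$ fixed values. For $f\circ\ell\in\mathcal R$, some $\ell\circ V_\sigma$ is surjective. So $\mathcal H_1$ hits $\mathcal R$, and its size $M$ is at most $(n^2+1)h(q)$.

Let $\gamma(u)$ be a polynomial curve of degree less than $M$ through all points of $\mathcal H_1$. This curve also hits $\mathcal R$.

**Step 2: arbitrary formulas.** Let $0\ne F=f\circ\ell\in\mathcal O_1(n)$ have coefficients in $K$. Fix a read-once formula for $f$, and put $a=\ell(\gamma(u))$.

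Property (P) holds at $a$. Indeed, a critical fragment is nonconstant, so it contains a variable $z$. This variable is private because the formula is read-once. By (1), the derivative of the fragment with respect to $z$ is a product of its multiplicands, which is nonzero at $a$.

Every critical fragment has more than $q$ variable leaves. Otherwise its polynomial $g$ would satisfy $0\ne g\circ\ell\in\mathcal R$, and hence $g(a)\ne0$.

There are at most $q^2$ variable leaves in total, so Lemma 7 uses at most $q$ fragments. By (5), $\operatorname{in}_{\gamma(u)}F$ belongs to $\mathcal R$ over $K(u)$. It is therefore nonzero at some $p\in\mathcal H_1$. This value is a coefficient in $\varepsilon$ of
$$F(\gamma(u)+\varepsilon p).$$
So this polynomial is nonzero. Its degree is less than $nM$ in $u$ and at most $n$ in $\varepsilon$.

Let $p$ range over $\mathcal H_1$, let $u$ take $nM$ values, and let $\varepsilon$ take $n+1$ values. The points $\gamma(u)+\varepsilon p$ form a hitting set of size
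$$h(n)\le n(n+1)M^2\le n^7h(q)^2.$$

**Step 3: the recursion.** A $3\times3$ grid hits $\mathcal O_1(2)$. For $n_j=2^{2^j}$, induction gives $h(n_j)\le n_j^{7j+4}$. For general $n$, take the least $n_j\ge n$, which is at most $n^2$, and project onto the first $n$ coordinates.

The construction uses only interpolation and evaluation. In characteristic zero, use initial segments of the nonnegative integers for all interpolation nodes and parameter values. The Lagrange polynomials then take integer values. Each level increases the bit lengths by at most $\operatorname{poly}(n,M)$, so the time bound also holds for bit complexity. ∎

## 8. Hitting sets for read-$k$ formulas

In this section the characteristic is zero or exceeds $k$. This assumption is used only in the next lemma.

**Lemma 9.** Suppose a read-$k$ formula is regular at $b$ and computes a polynomial $g$ that depends on $z$. Then $\partial_zg\ne0$ and $\operatorname{ord}_b\partial_zg<d_{2k}$.

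*Proof.* Put $\zeta=1-g(b)$. The expression
$$(g+\zeta)+(-1)\cdot(g|_{z=b_z}+\zeta)$$
is a nonzero read-$2k$ formula that is regular at $b$. After shifting by $b$, it consists of exactly the terms of $g(b+x)$ that contain $z$. By Theorem 3, one of these terms has degree less than $d_{2k}$. Its exponent of $z$ lies between $1$ and $k$, so it survives differentiation. ∎

**Proof of Theorem 2(a).** Let $\Gamma(u)$ be a polynomial curve of degree $n^{O(\log\log n)}$ through the hitting set of Proposition 8. Define
$$G_0=0,\qquad G_k=G_{k-1}+U_{d_{2k}}+\varepsilon_k\Gamma(u_k).$$
We show by induction that $G_k$ hits $\mathcal O_k(n)$. The class $\mathcal O_0(n)$ consists of constants.

Let $0\ne F=f\circ\ell$, where $f$ is computed by a read-$k$ formula $\Phi$. Put
$$p=G_{k-1}+U_{d_{2k}},\qquad a=\ell(p),\qquad b=\ell(G_{k-1}).$$
We verify (P) for $\Phi$ at $a$.

Let $\Psi$ be a critical fragment computing $g$, and write $g_v$ for the polynomials at its nodes. Call a node $v$ of $\Psi$ *full* if $g_v$ depends on a variable that labels $k$ leaves of $\Psi$ below $v$.

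If $v$ is not full, we can set every variable read $k$ times below $v$ to zero without changing $g_v$. So $g_v$ has a read-$(k-1)$ formula, and the induction hypothesis gives
$$v\text{ not full and }g_v\ne0\quad\Longrightarrow\quad g_v(b)\ne0. \tag{7}$$

Since $g(a)=0$, specializing $U_{d_{2k}}$ to zero gives $g(b)=0$. By (7), the root of $\Psi$ is full. Choose a deepest full node $v$, and a variable $z$ witnessing that it is full.

The multiplicands within the subformula at $v$ are proper descendants of $v$, so they are not full. They are nonzero polynomials because $\Psi$ is regular at $a$. By (7), this subformula is regular at $b$. Lemma 9, together with (5) and (6), gives $\partial_zg_v(a)\ne0$.

All $k$ occurrences of $z$ in $\Phi$ lie in $\Psi$ below $v$. Hence $z$ is private to $\Psi$, and (1) gives
$$\partial_zg=\alpha\,\partial_zg_v,$$
where $\alpha$ is a product of multiplicands of $\Psi$. Since $\alpha(a)\ne0$, property (P) follows.

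By Lemma 7 and (5), $\operatorname{in}_pF$ belongs to $\mathcal O_1(n)$ over the field extended by the seeds of $p$. It is therefore nonzero at $\Gamma(u_k)$. This value is a coefficient in $\varepsilon_k$ of $F(G_k)$, so $F(G_k)\ne0$.

Finally, $F(G_k)$ has degree at most $k\,n^{O(\log\log n)}$ in each of $u_1,\dots,u_k$. It has $\sum_{j\le k}(2d_{2j}+1)=O(d_{2k})$ other seeds, and degree at most $kn^2$ in each of them. Evaluating $G_k$ on the corresponding grid gives a hitting set of size $(kn)^{O(d_{2k}+k\log\log n)}$. ∎

## 9. What remains open

Our hitting sets are not of polynomial size. However, Section 8 uses Proposition 8 only through its statement. So, in characteristic zero or greater than $k$, polynomial-size hitting sets for orbits of read-once formulas, valid over extension fields, would give polynomial-size hitting sets for $\mathcal O_k(n)$ for every fixed $k$.

The dependence of our exponent on $k$ is $k^{O(k^2)}$, compared with $k^{O(k)}$ in the multilinear case [AvMV15]. We do not know whether Theorem 3 holds with a bound polynomial in $k$.

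## References

- [AFSSV18] M. Anderson, M. Forbes, R. Saptharishi, A. Shpilka, B. L. Volk. Identity testing and lower bounds for read-$k$ oblivious algebraic branching programs. *ACM Trans. Comput. Theory* 10(1), 2018.
- [AGKS13] M. Agrawal, R. Gurjar, A. Korwar, N. Saxena. Hitting-sets for low-distance multilinear depth-3. arXiv preprint, December 2013.
- [ASS13] M. Agrawal, C. Saha, N. Saxena. Quasi-polynomial hitting-set for set-depth-$\Delta$ formulas. *STOC*, 2013.
- [ASSS16] M. Agrawal, C. Saha, R. Saptharishi, N. Saxena. Jacobian hits circuits. *SIAM J. Comput.* 45(4), 2016.
- [AvMV15] M. Anderson, D. van Melkebeek, I. Volkovich. Deterministic polynomial identity tests for multilinear bounded-read formulae. *Comput. Complexity* 24, 2015.
- [BMS13] M. Beecken, J. Mittmann, N. Saxena. Algebraic independence and blackbox identity testing. *Inform. and Comput.* 222, 2013.
- [GR08] A. Gabizon, R. Raz. Deterministic extractors for affine sources over large fields. *Combinatorica* 28, 2008.
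- [Kal85] K. Kalorkoti. A lower bound for the formula size of rational functions. *SIAM J. Comput.* 14(3), 1985.
- [KS26] N. Kaplan, A. Shpilka. Polynomial identity testing for read-4 arithmetic formulas. *CCC*, 2026; ECCC TR26-076.
- [MRS14] M. Mahajan, B. V. R. Rao, K. Sreenivasaiah. Monomials, multilinearity and identity testing in simple read-restricted circuits. *Theoret. Comput. Sci.* 524, 2014.
- [MS21] D. Medini, A. Shpilka. Hitting sets and reconstruction for dense orbits in $\mathrm{VP}_e$ and $\Sigma\Pi\Sigma$ circuits. *CCC*, 2021; arXiv:2102.05632.
- [MV18] D. Minahan, I. Volkovich. Complete derandomization of identity testing and reconstruction of read-once formulas. *ACM Trans. Comput. Theory* 10(3), 2018.
- [Pra19] G. Prakriya. Doctoral thesis, 2019, as cited in [KS26].
- [ST21] C. Saha, B. Thankey. Hitting sets for orbits of circuit classes and polynomial families. *RANDOM*, 2021.
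- [SV15] A. Shpilka, I. Volkovich. Read-once polynomial identity testing. *Comput. Complexity* 24, 2015.
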